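\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{reptheorem}[1]{\medskip\noindent\textbf{Theorem~\ref{#1} (restated).}\itshape}{\par\medskip}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\x}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\title{Smaller Hitting-sets for ROABP in Unknown and Known Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smaller hitting-sets for $n$-variate read-once oblivious algebraic branching programs (ROABP) of width $w$ and individual degree $d$. When the variable order is unknown, $2\le w\le n$, and the characteristic is zero or exceeds $d$, our hitting-set has size $d^{O(1)}n^{O(\log w\cdot\log u)}$, where $u=2\log n/\log w$. For all $w=n^{o(1)}$ this improves the $(nwd)^{O(\log n)}$ bound of Agrawal--Gurjar--Korwar--Saxena, as well as its improvement by Guo--Gurjar (RANDOM 2020). For polylogarithmic width, the exponent of $n$ falls from $O(\log n/\log\log n)$ to $O((\log\log n)^2)$.

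When the order is known, we obtain size $(nwd)^{O(\log n/\log\log n)}$ for every width and over every field. To our knowledge, this is the first $n^{o(\log n)}$ bound for polynomial width, where the best bound had remained the $n^{O(\log n)}$ of Forbes--Shpilka (FOCS 2013). The main new tool is a polynomial bound on the length of a sorted list of words whose suffixes have no long decreasing subsequence.
\end{abstract}

\section{Introduction}

{\em Polynomial Identity Testing} asks whether a given algebraic computation yields the zero polynomial. A {\em whitebox} test may inspect the computation, while a {\em blackbox} test may only evaluate it. A deterministic blackbox test amounts to a {\em hitting-set}, a fixed set of points on which no nonzero polynomial of the class vanishes identically. See \cite{SY10} for background and for the connection to lower bounds.

We study {\em read-once oblivious algebraic branching programs} (ROABP). Such a program multiplies $n$ matrices of dimension $w$, and the entries of each matrix are polynomials of degree at most $d$ in a variable of its own. The hitting-set problem has two versions, according to whether the order of the variables in the product is known.

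Raz and Shpilka \cite{RS05} gave a polynomial-time whitebox test. Forbes and Shpilka \cite{FS13} gave a hitting-set of size $(nwd)^{O(\log n)}$ for known order. After work of Forbes, Saptharishi and Shpilka \cite{FSS14}, the same size was reached for unknown order by Agrawal, Gurjar, Korwar and Saxena \cite{AGKS15}, who introduced basis isolation.

Two later results improve these bounds for small width, in zero or large characteristic. Gurjar, Korwar and Saxena \cite{GKS17} obtained $d^{O(1)}n^{O(\log w)}$ for known order. For unknown order, Guo and Gurjar \cite{GG20} obtained
\begin{equation}\label{eq:GG}
d^{O(1)}\,(nw)^{O\left(\log n/\max\{1,\ \log\log n-\log\log w\}\right)},
\end{equation}
with a weaker bound in other characteristics. The recent account in \cite{KST26} lists these as the current bounds.\footnote{The preprint \cite{SS26} announces the bound $n(wd)^{O(w^2)}$. We could not verify it and do not use it. It would be smaller than the bound of Theorem~\ref{thm:unknown} only for widths below $\log n$.} Polynomial-size hitting-sets were found this year for polynomials with few partial derivatives, and for noncommutative programs evaluated at matrices \cite{OAI26,BLM26}. Those results do not cover general ROABP evaluated at scalars.

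Our first result improves the main theorem of \cite{AGKS15} and the bound \eqref{eq:GG}.

\begin{theorem}\label{thm:unknown}
Put $W=w$ if the characteristic is zero or exceeds $d$, and $W=wd$ otherwise. Let $w\ge2$ and $W\le n$, and put $u=2\log n/\log W$. Then $n$-variate ROABP of width $w$ and individual degree $d$, in unknown order, have an explicit hitting-set of size
$d^{O(1)}\,n^{O(\log W\cdot\log u)}$.
\end{theorem}

\begin{remark}
In terms of $u$, the exponent of $n$ is of order $\log n/\log u$ in \eqref{eq:GG}, and of order $(\log n\cdot\log u)/u$ here. For constant $W$ it is $O(\log\log n)$. For multilinear ROABP over any field, the detailed version in Section~\ref{sec:unknown} gives the exponent $O(\log w+\log\log w\cdot\log\log n)$.
\end{remark}

Like \cite{ASS13,FSS14}, we shift the variables until some monomial of low degree appears. Like \cite{GKST17,FGS18}, we obtain the shifts from isolating weights. Hashing the variables appears in \cite{FSS14}, and merging many blocks in one round appears in \cite{GG20}. Our new step is a recursion on the number of variables that matter. After a suitable degeneration, a product of $b$ blocks involves only $(bW)^{O(1)}$ variables, so that merging them is a small instance of the same problem.

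For $w=n^{\Omega(1)}$, all the bounds above are $n^{\Theta(\log n)}$ or worse, even in known order. Our second result lowers this exponent.

\begin{theorem}\label{thm:known}
Over every field, $n$-variate ROABP of width $w$ and individual degree $d$, in known order, have an explicit hitting-set of size $(nwd)^{O(\log n/\log\log n)}$.
\end{theorem}

The construction follows \cite{FS13}, which merges two blocks of variables per round at polynomial cost. We merge $(\log n)^{1/4}$ blocks per round at polynomial cost. To do so, we bound the number of corners of a Newton polygon; see \cite{KPTT15} for related questions. This is close to counting the breakpoints of a parametric shortest path. For $b$ layers of width $M$, Gusfield's argument \cite{Gus80} gives $M^{O(\log b)}$ breakpoints, and superpolynomial growth does occur for general slopes \cite{Car83,MS01}. We obtain $M^{O(1)}$ when the slopes are lexicographic and $b\le(\log M)^{1/4}$.

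In the boolean setting, van Melkebeek and Prakriya \cite{MP19} isolate paths with $O(\log^{3/2}n)$ bits by letting the weights of different rounds add up. Their work suggested the additive accounting of degrees that we use. They put weights on the vertices of the graph, which a black box does not expose.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Hitting-set}
We call a hitting-set {\em explicit} if it can be listed with a number of field operations polynomial in the stated size bound. If the field $\F$ has too few elements for a construction, the points are taken from an extension.

\subsection{Notation}
Logarithms are binary unless stated otherwise, and $\K$ denotes an extension of $\F$. We assume $w\ge2$ and put $k=w^2$. If two spaces of polynomials $U,U'$ use disjoint variables, we identify $U\otimes U'$ with the span of their products. We write $V(\x+a)$ for $\{g(\x+a): g\in V\}$, with scalars extended to a field containing the entries of $a$.

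\subsection{Arithmetic Branching Programs}
An ROABP computes $f=v^{\top}A_1(x_{\pi(1)})\cdots A_n(x_{\pi(n)})v'$. Here $v,v'\in\F^w$, each $A_i$ is a $w\times w$ matrix of univariate polynomials of degree at most $d$, and the permutation $\pi$ is the {\em order}.

Let $V\subseteq\K[\x]$ be a finite-dimensional space and $I$ a set of variables. View the members of $V$ as polynomials in the variables outside $I$, and let $V_I\subseteq\K[I]$ be the span of all their coefficients. This operation commutes with shifts and with field extensions. We have $(V_I)_J=V_J$ for $J\subseteq I$, and
\begin{equation}\label{eq:tensor}
V\subseteq V_{I_1}\otimes\dots\otimes V_{I_b}\qquad\text{for every partition } I_1,\dots,I_b \text{ of the variables.}
\end{equation}

Call $V$ {\em narrow}, with respect to an order of the variables, if $\dim V_I\le k$ for every interval $I$ of that order. The span of $f$ is narrow, because $V_I$ then lies in the span of the entries of the product of the layers in $I$. This is the only property of ROABP that we use, apart from the degree bound.

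\subsection{Weights and the Kronecker Map}
A weight function $\omega$ gives each variable a nonnegative integer, and extends additively to monomials. We also use tuples of weight functions, compared lexicographically. The {\em initial form} $\ini_\omega g$ is the sum of the terms of $g$ of least weight, and $\ini_\omega V$ is the span of the initial forms of the members of $V$.

By Gaussian elimination, $V$ has a basis whose initial forms are a basis of $\ini_\omega V$. Multiplying two such bases gives the first of the following facts, and \eqref{eq:tensor} then gives the second:
\begin{equation}\label{eq:initial}
\ini_\omega(U\otimes U')=\ini_\omega U\otimes\ini_\omega U',\qquad (\ini_\omega V)_I\subseteq\ini_\omega(V_I).
\end{equation}
In particular, $\ini_\omega V$ is narrow if $V$ is.

\begin{lemma}[Kronecker map, see {\cite[Section 2]{AGKS15}}]\label{lem:kron}
Given $m,D,P$, one can construct $(mDP)^{O(1)}$ weight functions on $m$ variables, with values at most $(mDP)^{O(1)}$, with the following property. For any $P$ pairs of distinct monomials of individual degree at most $D$, one of the functions gives different weights to the two members of every pair.
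\end{lemma}

\section{Hitting-set for unknown order: Theorem~\ref{thm:unknown}}\label{sec:unknown}

Put $\delta=\min\{k-1,\lfloor d\log k\rfloor\}$ if the characteristic is zero or exceeds $d$, and $\delta=\lfloor d\log k\rfloor$ otherwise. Note that $\delta\ge2$. Put $\kappa=\max\{k,\delta\}$.

For $g\ne0$, let $\ord g$ be the least degree of a monomial of $g$. Let $\ord V$ be the maximum of $\ord g$ over nonzero $g\in V$. By \eqref{eq:initial} with all weights equal to one, $\ord(U\otimes U')=\ord U+\ord U'$.

\begin{definition}
A space $V$ is {\em shallow} if $\ord V\le\delta$. Equivalently, deleting all terms of degree above $\delta$ is injective on $V$.
\end{definition}

Our goal is a shift that makes every narrow space shallow. We begin with two standard facts.

\begin{lemma}\label{lem:sparse}
If $U$ is spanned by at most $k$ monomials of individual degree at most $d$, then $U(\x+\one)$ is shallow.
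\end{lemma}
\begin{proof}
Let $g\ne0$ have at most $s$ terms and individual degree at most $d$. We show $\ord g(\x+\one)\le d\log s$ by induction on the number of variables. Write $g=\sum_{j\le d}x_1^jg_j$. If only one $g_j$ is nonzero, then $g(\x+\one)$ and $g_j(\x+\one)$ have the same order. Otherwise, some nonzero $g_j$ has at most $s/2$ terms. The coefficients of $g(\x+\one)$ with respect to $x_1$ span a space containing $g_j(\x+\one)$. So one of them has order at most $d\log(s/2)$, and $\ord g(\x+\one)\le d+d\log(s/2)=d\log s$.

Now let the characteristic be zero or exceed $d$. Fix one term of $g$. Any other term has a different exponent $e$ in some variable $x_i$. The operator $x_i\partial_i-e$ kills that term and multiplies the fixed term by a nonzero scalar. So at most $s-1$ first-order operators turn $g$ into a nonzero multiple of a monomial, which does not vanish at $\one$. Hence $\ord g(\x+\one)\le s-1$.
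\end{proof}

For a vector $a$ and a new variable $t$, write $t^\omega a$ for the vector with entries $t^{\omega(x_i)}a_i$.

\begin{lemma}[Lifting]\label{lem:lift}
If $(\ini_\omega V)(\x+a)$ is shallow, then so is $V(\x+t^\omega a)$.
\end{lemma}
\begin{proof}
Take a basis $(g_j)$ of $V$ with independent initial forms, of weights $c_j$. Each $t^{-c_j}g_j(t^\omega(\x+a))$ is a polynomial in $t$ and $\x$, and equals $(\ini_\omega g_j)(\x+a)$ at $t=0$. The truncations of these polynomials to degree $\delta$ in $\x$ are independent at $t=0$, and hence are independent over the field of rational functions in $t$. Rescaling each $x_i$ by $t^{-\omega(x_i)}$ does not change orders, and gives the claim.
\end{proof}

The next lemma is a version of basis isolation \cite{AGKS15}. It halves the degree, as in depth reduction \cite{VSBR83}, instead of halving the number of layers.

\begin{lemma}[Isolation in low degree]\label{lem:isolate}
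For $D\ge2$, one can construct a set $\Omega(m,D)$ of weight functions on $m$ variables, with size and values at most $(mkD)^{O(\log D)}$, such that the following holds. For every narrow $V$ in $m$ variables, there is $\omega\in\Omega(m,D)$ such that, for every interval $I$ and every nonzero $g\in V_I$ with $\ord g\le D$, the form $\ini_\omega g$ is a single term of degree $\ord g$.
\end{lemma}
\begin{proof}
Let $V_I^j$ be the space of homogeneous parts of degree $j$ of the members of $V_I$. Its dimension is at most $k$. Put $R=\lceil\log(D+1)\rceil$. We choose $\omega_1,\dots,\omega_R$ from the family of Lemma~\ref{lem:kron}, maintaining this invariant: under $(\omega_1,\dots,\omega_r)$, the initial form of every nonzero member of $V_I^j$ is a single term, for all $I$ and all $j\le D$ with $j<2^r$. It is trivial for $r=0$.

Assume it for $r$, and let $2^r\le j<2^{r+1}$ with $j\le D$. Read a monomial of degree $j$ along $I$, and let $x_p$ be the variable at which the running degree first exceeds $j/2$. Let $I',I''$ be the parts of $I$ before and after $x_p$, and let $j',j''$ be the degrees of the monomial in them. Both degrees are less than $2^r$. Grouping terms by $(p,j',j'')$ writes any $g\in V_I^j$ as a sum of at most $m(D+1)^2$ polynomials with disjoint sets of monomials. By \eqref{eq:tensor}, each summand lies in the corresponding space
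\[
V_{I'}^{j'}\otimes\K x_p^{\,j-j'-j''}\otimes V_{I''}^{j''}.
\]
By the invariant and \eqref{eq:initial}, the initial space of this product is spanned by at most $k^2$ monomials. So the initial forms of all members of $V_I^j$ are supported on one set of at most $m(D+1)^2k^2$ monomials. There are at most $m^2D$ such sets. Choose $\omega_{r+1}$ to be injective on each of them. This gives the invariant for $r+1$.

Finally, let $Q$ exceed $D$ times the largest value in the family, and put
$\omega(x_i)=Q^R+\sum_r Q^{R-r}\omega_r(x_i)$.
This orders the monomials of degree at most $D$ first by degree and then by $(\omega_1,\dots,\omega_R)$. All monomials of higher degree are heavier. Let $\Omega(m,D)$ consist of the functions $\omega$ arising from all choices of $\omega_1,\dots,\omega_R$.
\end{proof}

Different spaces will need different shifts. Interpolation, as in \cite{FSS14,GKST17}, gives one shift that serves them all.

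\begin{lemma}[Combining shifts]\label{lem:combine}
Suppose we are given $J$ vectors in $\F[t_1,t_2]^m$, of degree at most $\Delta_i\ge1$ in $t_i$. For $e\ge1$, one can construct $G\in\F[t]^m$ of degree $O((kme)^2J\Delta_1\Delta_2)$ with the following property. If $V$ has dimension at most $k$ and individual degree at most $e$, and one of the given vectors shifts $V$ to a shallow space, then so does $G$.
\end{lemma}
\begin{proof}
Interpolate the list by a vector $a(t_1,t_2,y)$ of degree less than $J$ in $y$. Fix a basis of $V$. The space $V(\x+z)$ is shallow exactly when some maximal minor of its matrix of coefficients of degree at most $\delta$ is nonzero. Each minor is a polynomial in $z$ of degree at most $E=kme$. By hypothesis, some minor is nonzero at $z=a(t_1,t_2,y)$. It has degree at most $E\Delta_i$ in $t_i$, so it stays nonzero under $t_1=t$, $t_2=t^{2E\Delta_1}$, $y=t^{4E^2\Delta_1\Delta_2}$. Let $G$ be the image of $a$ under this substitution.
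\end{proof}

\begin{definition}
A vector $G\in\F[t]^m$ is an {\em $(m,e,b)$-shift} if the following holds for every field $\K\supseteq\F$ over which $t$ is transcendental. Let $V\subseteq\K[x_1,\dots,x_m]$ be narrow, in any order, with individual degree at most $e$. Suppose that order splits into at most $b$ intervals $I$ with $V_I$ shallow. Then $V(\x+G)$ is shallow.
\end{definition}

Variables that do not occur in $V$ can be deleted from the order, or appended to it, without affecting these conditions. We build shifts by alternating two operations. The first increases the number of blocks.

\begin{lemma}\label{lem:square}
From an $(m,e,b)$-shift $G$ of degree at most $\Delta\ge1$, one can construct an $(m,e,b^2)$-shift of degree $(kme)^{O(1)}\Delta^2$.
\end{lemma}
\begin{proof}
Arrange the intervals into at most $b$ groups, each consisting of at most $b$ consecutive intervals. Shifting by $G(t_1)$ makes $V_J$ shallow for every group $J$. Over $\K(t_1)$, a further shift by $G(t_2)$ makes the whole space shallow. Apply Lemma~\ref{lem:combine} to the single vector $G(t_1)+G(t_2)$.
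\end{proof}

The second operation increases the number of variables. Put $e_0=\min\{d,\delta\}$.

\begin{lemma}\label{lem:variables}
Let $b\ge\kappa$ and $1\le e\le d$. From a $(b^6,e_0,b)$-shift $G$ of degree at most $\Delta\ge1$, one can construct an $(m,e,b)$-shift of degree $(m\kappa)^{O(\log\delta)}e^{O(1)}\Delta$, for any $m$.
\end{lemma}
\begin{proof}
Let $V$ and its intervals $I_j$ be as in the definition of an $(m,e,b)$-shift. By Lemma~\ref{lem:isolate}, there is $\omega\in\Omega(m,\delta)$ for which every $\ini_\omega(V_{I_j})$ is spanned by at most $k$ monomials of degree at most $\delta$. Put $U=\ini_\omega V$. By \eqref{eq:initial}, $U$ is narrow, each $U_{I_j}$ is shallow, and $U$ has individual degree at most $e_0$. Moreover, $U$ involves at most $bk\delta\le b^3$ variables.

Take a prime $m<p\le2m$. By \cite{FKS84}, any set of at most $r$ indices is mapped injectively by one of the functions $h(i)=(ci\bmod p)\bmod r^2$, $1\le c<p$. Use $r=b^3$, and choose $h$ injective on the variables of $U$. Index the entries of $G$ by the residues modulo $b^6$, and put $a_i=G_{h(i)}(t_2)$. Renaming the variables by $h$ shows that $U(\x+a)$ is shallow. By Lemma~\ref{lem:lift}, so is $V(\x+t_1^\omega a)$. Now apply Lemma~\ref{lem:combine} to the list of these shifts over all $\omega$ and $h$.
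\end{proof}

\begin{lemma}[Shift construction]\label{lem:shift}
Let $b_s=\kappa^{2^s}$. For every $s\ge0$, one can construct a $(b_s^6,e_0,b_s)$-shift of degree at most $\Delta_s$, where
\[
\log\Delta_s=O\big(2^s\log\kappa\cdot(\log\kappa+s\log\delta)\big).
\]
\end{lemma}
\begin{proof}
For $s=0$, inclusion \eqref{eq:tensor} gives $\ord V\le\kappa\delta\le\kappa^2$. So for some $\omega\in\Omega(\kappa^6,\kappa^2)$, the space $\ini_\omega V$ is spanned by at most $k$ monomials. By Lemmas~\ref{lem:sparse} and~\ref{lem:lift}, $V(\x+t^\omega\one)$ is shallow. Lemma~\ref{lem:combine} gives $\Delta_0=\kappa^{O(\log\kappa)}$.

To pass from $s$ to $s+1$, apply Lemma~\ref{lem:variables} with $m=b_{s+1}^6$ and $e=e_0$, and then Lemma~\ref{lem:square}. This gives
$\log\Delta_{s+1}\le2\log\Delta_s+O(2^s\log\kappa\log\delta)$.
Divide by $2^{s+1}$ and sum.
\end{proof}

\begin{reptheorem}{thm:unknown}
If $\kappa\le n^2$, then $n$-variate ROABP of width $w$ and individual degree $d$, in unknown order, have an explicit hitting-set of size
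\[
d^{O(1)}\,n^{O\left(\log\kappa+\log\delta\cdot\log(2+\log n/\log\kappa)\right)}.
\]
\end{reptheorem}
\begin{proof}
Take the least $s$ with $b_s\ge n$. Then $2^s\log\kappa=O(\log n)$ and $s=O(\log(2+\log n/\log\kappa))$. Lemmas~\ref{lem:shift} and~\ref{lem:variables} give an $(n,d,b_s)$-shift $G$ whose degree is within the claimed bound.

Let $f\ne0$ be computed by an ROABP, and let $V$ be its span. For each variable $x_i$, the initial space of $V_{\{x_i\}}$ under weight one is spanned by monomials. By Lemmas~\ref{lem:sparse} and~\ref{lem:lift}, shifting by $t_0\one$ makes all these $n$ spaces shallow. Therefore $f(\x+t_0\one+G(t_1))$ has order at most $\delta$. By Lemma~\ref{lem:isolate}, it has a unique term of least weight for some $\omega\in\Omega(n,\delta)$. Hence
\[
f\big(t_0\one+G(t_1)+t_2^\omega\one\big)\ne0 .
\]
The degrees of this trivariate polynomial are within the claimed bound. Evaluating it on a grid, for every $\omega$, gives the hitting-set.
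\end{proof}

The version in the introduction follows because $\delta\le\kappa$ and $W^{1/2}\le\kappa\le W^2$.

\section{Hitting-set for known order: Theorem~\ref{thm:known}}\label{sec:known}

\noindent{\bf Proof Idea.}
We represent each block of variables by a curve, and merge $b$ blocks at a time. One merge needs a hitting-set for a $b$-variate ROABP. We give one with only polynomially many points, whose coordinates are very high powers of an auxiliary variable $\alpha$. It works even when the coefficients of the ROABP are arbitrary rational functions of $\alpha$. So the same $\alpha$ can be used in every round, and the high degrees add up instead of multiplying.

If a polynomial vanished at all these points, its dominant monomials would form a long sorted list of words. Low rank forbids long decreasing sequences among their suffixes. We first show that no such list exists.

\subsection{Sorted lists of words}

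Words are compared lexicographically, with the leftmost letter most significant.

\begin{lemma}\label{lem:words}
There is a constant $M_0$ such that the following holds for $M\ge M_0$ and $2\le b\le(\log M)^{1/4}$. Let $u_0<u_1<\dots<u_{N-1}$ be words of length $b$ over $\{0,\dots,M-1\}$. Suppose that for every position $t$, the suffixes starting at $t$ have no strictly decreasing subsequence of length $M+1$. Then $N<M^{2^{21}}$.
\end{lemma}

The proof occupies this subsection. Let $\nu$ be the power of two with $b\le\nu<2b$. Put $L=2^{20}\nu$ and $B=\lceil M^{1/\nu}\rceil\le M^{2/\nu}$. Suppose that $N\ge M^{2^{21}}$, and discard words so that $N=B^L$. A {\em level} is an integer between $0$ and $L$. Define the following functions of the index $i$.
\begin{itemize}
\item $X_t$ is the letter of $u_i$ at position $t$, and $X_{[t,j)}=X_t\cdots X_{j-1}$.
\item $T_\mu=\lfloor i/B^{L-\mu}\rfloor$ consists of the first $\mu$ digits of $i$ in base $B$.
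\item $Z_t$ is the greatest length of a strictly decreasing subsequence of the suffixes starting at $t$ that ends at index $i$.
\end{itemize}
Then $Z_t$ takes at most $M$ values, and $Z_1$ is constant. On the indices with a given value of $Z_t$, the suffix starting at $t$ is nondecreasing, and hence so is every $X_{[t,j)}$.

\subsubsection{Passing to entropy}
Entropy $H$ and mutual information $I$ are measured in base $B$. The following step is a simple form of the uniformization in \cite{ANSTV07}.

\begin{claim}\label{cl:regular}
There is a set $S$ of indices such that, for a uniformly random index in $S$:
\begin{enumerate}
\item[(a)] $H(Z_t),H(X_t)\le\nu$, and $H(T_{\mu'}\mid T_\mu)\ge\mu'-\mu-1$ for all levels $\mu\le\mu'$;
\item[(b)] for all $t\le j\le b+1$ and all $\mu$, either $H(X_{[t,j)}\mid Z_t,T_\mu)\le1$ or $H(T_\mu\mid Z_t,X_{[t,j)})\le1$.
\end{enumerate}
\end{claim}
\begin{proof}
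There are $q=O(b^2)$ functions of the form $(Z_t,X_{[t,j)})$ or $(Z_t,T_\mu)$. Put $\Lambda=1+\log N=O(\log M)$. We have $\log(4\Lambda^q)=O(\sqrt{\log M}\log\log M)$ and $\log B\ge\frac12(\log M)^{3/4}$. So $4\Lambda^q\le B$ for large $M$.

Classify each index by the sizes of its fibres under these $q$ functions, each rounded down to a power of two. Let $S$ be a largest class. Then $|S|\ge N/\Lambda^q\ge B^{L-1}$. Hence $H(T_{\mu'})\ge H(T_L)-(L-\mu')\ge\mu'-1$, while $H(T_\mu)\le\mu$. Also $\log_BM\le\nu$. This proves (a).

Let $g$ be one of the $q$ functions. Its fibres that meet $S$ have sizes in $[\sigma,2\sigma)$ for some $\sigma$. So $|g(S)|\le N/\sigma$, and every value of $g$ has probability less than $2\sigma\Lambda^q/N$. Therefore $H(g)\ge\log_B|g(S)|-\log_B(2\Lambda^q)$.

Write $Y=X_{[t,j)}$. For a fixed value of $Z_t$, both $Y$ and $T_\mu$ are nondecreasing in the index. So the number of values of $(Z_t,Y,T_\mu)$ on $S$ is at most the number for $(Z_t,Y)$ plus the number for $(Z_t,T_\mu)$. It follows that
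\[
H(Z_t,Y,T_\mu)\le\max\{H(Z_t,Y),H(Z_t,T_\mu)\}+\log_B(4\Lambda^q),
\]
which gives (b).
\end{proof}

Define the {\em reach} $r_t(\mu)$ to be the largest $j\in[t,b+1]$ with $H(X_{[t,j)}\mid Z_t,T_\mu)\le1$. It is nondecreasing in $\mu$. Informally, it says how far one can read from position $t$ without learning more than the first $\mu$ digits of the index. We have
\begin{equation}\label{eq:letter}
r_t(\mu)>t\qquad\text{whenever }\mu\ge2\nu+3.
\end{equation}
Indeed, if $r_t(\mu)=t$, then (a) and (b) give $\mu-1\le H(T_\mu)\le H(Z_t,X_t)+1\le2\nu+1$.

Put $E_t(\mu)=X_{[t,r_t(\mu))}$ and
\[
\Psi_t(\mu)=I(Z_t;T_\mu)+I\big(Z_t;\,T_\mu,E_t(\mu)\big).
\]
Both summands are nondecreasing in $\mu$ and lie in $[0,\nu]$. Write $\Psi_t[\lambda,\mu]=\Psi_t(\mu)-\Psi_t(\lambda)$. The next claim joins two stretches of the word, at a price measured by $\Psi$.

\begin{claim}[Joining]\label{cl:join}
Let $s\le t$ be positions and $\lambda\le\mu\le\mu'$ levels. Then $r_s(\mu')\ge r_t(\mu)$ in each of these cases:
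\begin{enumerate}
\item[(i)] $r_s(\mu)\ge r_t(\lambda)$ and $\mu'-\mu>4+\Psi_t[\lambda,\mu]+\Psi_s[\mu,\mu']$;
\item[(ii)] $r_s(\mu)\ge t$ and $\mu'-\mu>4+2\nu$.
\end{enumerate}
\end{claim}
\begin{proof}
Put $Y=X_{[s,r_t(\mu))}$. In both cases, $E_s(\mu)$ and $E_t(\mu)$ together determine $Y$. In case (i), $E_s(\mu)$ contains $E_t(\lambda)$, and
\[
H\big(E_t(\mu)\mid T_\mu,E_t(\lambda)\big)\le1+I\big(Z_t;E_t(\mu)\mid T_\mu,E_t(\lambda)\big)\le1+\Psi_t[\lambda,\mu].
\]
In case (ii), $H(E_t(\mu)\mid T_\mu)\le1+\nu$. Hence $H(Y\mid Z_s,T_\mu)\le2+\eta$, where $\eta=\Psi_t[\lambda,\mu]$ in case (i) and $\eta=\nu$ in case (ii).

Suppose $r_s(\mu')<r_t(\mu)$. By Claim~\ref{cl:regular}(b), $H(T_{\mu'}\mid Z_s,Y)\le1$. So
\[
3+\eta\ \ge\ H(T_{\mu'}\mid Z_s,T_\mu)\ \ge\ \mu'-\mu-1-I(Z_s;T_{\mu'}\mid T_\mu).
\]
The last mutual information is at most $\Psi_s[\mu,\mu']$, and also at most $\nu$. This contradicts the assumption on $\mu'-\mu$.
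\end{proof}

\subsubsection{Good levels}
Call a level $\mu$ {\em good for $t$} if, for every integer $y\ge1$ and all levels $\lambda\le\lambda'$ within distance $y$ of $\mu$, we have $\Psi_t[\lambda,\lambda']\le y/2^{10}$. Otherwise call it {\em bad for $t$}. The next claim is the Hardy--Littlewood maximal inequality in this setting.

\begin{claim}\label{cl:bad}
For each $t$, fewer than $2^{14}\nu$ levels are bad.
\end{claim}
\begin{proof}
For each bad $\mu$, choose an interval $[\mu-y,\mu+y]$ on which the condition fails. Select disjoint intervals among these greedily, in decreasing order of radius. The total increase of $\Psi_t$ is at most $2\nu$, so the selected radii sum to less than $2^{11}\nu$. Every bad level is within distance $2y$ of the centre of a selected interval of radius $y$. So there are at most $\sum(4y+1)<5\cdot2^{11}\nu$ bad levels.
\end{proof}

\subsubsection{A minimal configuration}
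Put $L_0=2^{19}\nu$. A {\em configuration} consists of positions $1\le a<c\le b$, a level $\mu\le L_0$, and a power of two $x$ with $2^{10}(c-a+1)\le x\le2^{17}\nu$, such that:
\begin{enumerate}
\item[(C1)] some level within distance $x$ of $\mu$ is good for $a$;
\item[(C2)] $r_a(\mu+x/4)\le c$;
\item[(C3)] every $t\in(a,c]$ has at least $(L_0-\mu)/4$ bad levels in $(\mu,L_0]$.
\end{enumerate}
The tuple $(1,b,L_0,2^{17}\nu)$ is a configuration. Indeed, $Z_1$ is constant, so every level is good for position $1$. The whole word determines $T_L$, so (C2) follows from Claim~\ref{cl:regular}(a). Condition (C3) is vacuous.

Fix a configuration $(a,c,\mu,x)$ with $c-a$ least and, subject to that, with $\mu$ least. By (C3) and Claim~\ref{cl:bad}, $\mu>L_0-2^{16}\nu$. All levels used below are within $2^{18}\nu$ of $\mu$. So they lie in $[2\nu+3,L]$, and \eqref{eq:letter} applies to them.

Let $\G_y$ be the set of positions in $[a,c]$ that have a good level within distance $y$ of $\mu$. These sets increase with $y$, and $a\in\G_x$. In the next two claims, $y$ is a power of two with $x\le y\le2^{17}\nu$.

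\begin{claim}\label{cl:gap}
If $s\in\G_y$, $s\le j\le c$, and $(s,j]$ is disjoint from $\G_{y/2}$, then $r_s(\mu-y)>j$.
\end{claim}
\begin{proof}
Suppose $r_s(\mu-y)\le j$. Then $s<j$ by \eqref{eq:letter}. We check that $(s,j,\mu-2y,4y)$ is a configuration, which contradicts minimality. The $y/2$ levels in $(\mu-y/2,\mu]$ are bad for every $t\in(s,j]$. Adding them to the bad levels above $\mu$ gives (C3). By Claim~\ref{cl:bad}, they also force $4y\le2^{17}\nu$. Position $s$ has a good level within $3y$ of $\mu-2y$, which gives (C1). Our supposition is (C2).
\end{proof}

\begin{claim}\label{cl:cross}
Let $s\le t$ be in $\G_y$, and let $|\lambda-\mu|\le y$. If $r_s(\lambda)\ge t$, then $r_s(\lambda+y/32)\ge r_t(\lambda)$.
\end{claim}
\begin{proof}
We use downward induction on $y$. If $y/32>4+2\nu$, apply Claim~\ref{cl:join}(ii). Otherwise $2y\le2^{17}\nu$, and we may assume the claim for $2y$.

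Put $\lambda_0=\mu-2y$. Let $p$ be the last position in $\G_{2y}\cap[s,t]$ with $r_p(\lambda_0)\le r_s(\lambda)$. It exists, because $s$ qualifies. We first show that
\begin{equation}\label{eq:helper}
r_p(\lambda)\ge r_t(\lambda_0).
\end{equation}
This is clear if $p=t$. Otherwise, let $p'\le t$ be the next position of $\G_{2y}$ after $p$. Claim~\ref{cl:gap} for $2y$ gives $r_p(\lambda_0)\ge p'$. The choice of $p$ gives $r_{p'}(\lambda_0)>r_s(\lambda)\ge t$. Apply the induction hypothesis to $(p,p')$, and then to $(p,t)$:
\[
r_p(\lambda_0+y/16)\ge r_{p'}(\lambda_0)\ge t,\qquad
r_p(\lambda_0+y/8)\ge r_t(\lambda_0+y/16).
\]
As $\lambda_0+y/8\le\lambda$, this proves \eqref{eq:helper}.

The positions $s,p,t$ lie in $\G_{2y}$. So each of $\Psi_s,\Psi_p,\Psi_t$ increases by at most $4y/2^{10}=y/256$ on $[\mu-2y,\mu+2y]$. Since $y\ge2^{11}$, we have $y/64>4+2\cdot y/256$. Claim~\ref{cl:join}(i), for the pair $(s,p)$ and the levels $\lambda_0\le\lambda\le\lambda+y/64$, gives
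\[
r_s(\lambda+y/64)\ge r_p(\lambda)\ge r_t(\lambda_0).
\]
A second application, for $(s,t)$ and $\lambda_0\le\lambda+y/64\le\lambda+y/32$, gives $r_s(\lambda+y/32)\ge r_t(\lambda+y/64)\ge r_t(\lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:words}]
Let $[i,j]\subseteq(a,c]$ be an interval with at most $(c-a+1)/2$ positions, and let $\mu+x/8\le\lambda\le\mu+x/4$. We claim that
\begin{equation}\label{eq:half}
r_a(\lambda)\ge i\quad\Longrightarrow\quad r_a(\lambda+x/16)>j.
\end{equation}
Let $s$ be the last position of $\{a\}\cup\G_{x/2}$ before $i$. Let $t$ be the first position of $\G_{x/2}$ in $[i,j]$, or $t=j+1$ if there is none. Then $s\in\G_x$, and Claim~\ref{cl:gap} gives $r_s(\lambda)\ge t$. By Claim~\ref{cl:cross} for $(a,s)$, we get $r_a(\lambda+x/32)\ge t$. This suffices if $t=j+1$.

If $t\le j$, then $r_t(\mu+x/8)>j$. For otherwise $t<j$ by \eqref{eq:letter}, and $(t,j,\mu,x/2)$ is a shorter configuration. Claim~\ref{cl:cross} for $(a,t)$ now gives $r_a(\lambda+x/16)\ge r_t(\lambda+x/32)>j$. This proves \eqref{eq:half}.

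The interval $(a,c]$ splits into at most two intervals of the allowed size. By \eqref{eq:letter}, $r_a(\mu+x/8)\ge a+1$. Applying \eqref{eq:half} to these intervals in turn gives $r_a(\mu+x/4)>c$. This contradicts (C2).
\end{proof}

\subsection{Few points of high degree}

From now on, $\K=\F(\alpha)$ and $N=M^{2^{21}}$.

\begin{lemma}\label{lem:points}
Let $M,b$ be as in Lemma~\ref{lem:words}. Let $g\in\K[y_1,\dots,y_b]$ be nonzero, with individual degree less than $M$. Suppose that for every $t$, the coefficient matrix of $g$ has rank at most $M$ when its rows are indexed by monomials in $y_1,\dots,y_{t-1}$ and its columns by monomials in $y_t,\dots,y_b$. Then
\[
g\big(\alpha^{\tau M^{b-1}},\alpha^{\tau M^{b-2}},\dots,\alpha^{\tau}\big)\ne0\qquad\text{for some integer }0\le\tau<N.
\]
\end{lemma}
\begin{proof}
Write $g=\sum_e c_e\mathbf y^e$. Regard each exponent vector $e$ as a word, and let $\langle e\rangle$ be the integer it represents in base $M$. The value of $g$ at the $\tau$-th point is $\sum_e c_e\alpha^{\tau\langle e\rangle}$. For a rational function, let $\deg$ be the degree of the numerator minus that of the denominator, with $\deg0=-\infty$.

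Suppose all $N$ values vanish. Then for each $\tau$, at least two words maximize $\deg c_e+\tau\langle e\rangle$. Let $u_\tau$ be the smallest maximizer. If $e$ is a maximizer for $\tau$ and $e'$ is one for $\tau+1$, adding the two inequalities shows that $\langle e'\rangle\ge\langle e\rangle$. Hence $u_0<u_1<\dots<u_{N-1}$.

By Lemma~\ref{lem:words}, there are a position $t$ and indices $\tau_0<\dots<\tau_M$ such that the suffixes $s_i$ of $u_{\tau_i}$ starting at $t$ strictly decrease. Let $p_i$ be the corresponding prefixes, and let $C_{ij}$ be the coefficient of the word $p_is_j$. Then $C_{ii}\ne0$, and maximality at $\tau_i$ gives
\[
\deg C_{ij}\le\deg C_{ii}+\tau_i\big(\langle s_i\rangle-\langle s_j\rangle\big).
\]
The $\tau_i$ strictly increase and the $\langle s_i\rangle$ strictly decrease. By the rearrangement inequality, $\sum_i\tau_i(\langle s_i\rangle-\langle s_{\pi(i)}\rangle)<0$ for every permutation $\pi$ other than the identity. So the diagonal term of $\det C$ has larger degree than every other term. Thus $C$ has rank $M+1$, contrary to the hypothesis.
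\end{proof}

\subsection{Merging many blocks}

\begin{reptheorem}{thm:known}
Over every field, ROABP of width $w$ and individual degree $d$, in the order $x_1,\dots,x_n$, have an explicit hitting-set of size $(nwd)^{O(\log n/\log\log n)}$.
\end{reptheorem}
\begin{proof}
We may assume $n\ge\max\{M_0,2^{16}\}$, since a grid suffices for bounded $n$. Put
\[
M=ndk,\qquad b=\lfloor(\log n)^{1/4}\rfloor,\qquad D=ndN,\qquad \ell=\lceil\log n/\log b\rceil .
\]
Fix $\theta\in\F^*$ of multiplicative order at least $D$. Any $D^2$ nonzero elements include one.

Let $f\ne0$ be computed by an ROABP, and let $V$ be its span over $\K$. A {\em curve} for an interval $I$ is a vector $\Gamma_I(y)\in\F[\alpha,y]^I$ of degree less than $k$ in $y$. Call it {\em faithful} if $g(\Gamma_I)\ne0$ for every nonzero $g\in V_I$. For a single variable, the curve $y$ is faithful.

We perform $\ell$ rounds. Each round groups the current intervals, $b$ at a time, into longer intervals. Suppose $I=I_1\cup\dots\cup I_b$ and we have faithful curves for the $I_j$. (If the last group is smaller, some of the variables $y_j$ below are unused.)

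\smallskip\noindent{\em Step 1: from $b$ curves to $N$ points.}
Let $g\in V_I$ be nonzero. By \eqref{eq:tensor}, and since a tensor product of injective maps is injective, the polynomial
$g(\Gamma_{I_1}(y_1),\dots,\Gamma_{I_b}(y_b))$
is nonzero. Its individual degree is less than $M$. Its coefficient matrices have rank at most $k$, because $V$ is narrow. By Lemma~\ref{lem:points}, $g$ is nonzero at one of the points
\[
P_\tau=\Big(\Gamma_{I_j}\big(\alpha^{\tau M^{b-j}}\big)\Big)_{1\le j\le b}\in\F[\alpha]^I,\qquad 0\le\tau<N.
\]

\noindent{\em Step 2: from $N$ points to one curve.}
This is the rank extraction of \cite{GR08,FS13}. Interpolate the $P_\tau$, at nodes in $\F$, by a vector $\Gamma'(y)$ of degree less than $N$. The map $g\mapsto g(\Gamma')$ is injective on $V_I$. Choose a basis $h_1,\dots,h_r$ of its image with distinct degrees $d_j<D$ in $y$; here $r\le k$. Consider
\[
\det\big(h_j(\beta\theta^{i})\big)_{0\le i<r,\ 1\le j\le r}
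\]
as a polynomial in $\beta$. Its degree is at most $kD$. Its leading coefficient is a nonzero multiple of the Vandermonde determinant of the distinct elements $\theta^{d_j}$. So for all but at most $kD$ values $\beta\in\F$, no nonzero $g\in V_I$ vanishes at all the points $\Gamma'(\beta\theta^i)$, $0\le i<k$. Let $\Gamma_I$ interpolate these $k$ points at nodes in $\F$. For every such $\beta$, it is a faithful curve.

\smallskip\noindent{\em The cost.}
A round has at most $n$ intervals. So a fixed set of $nkD+1$ field elements contains a value $\beta$ that works for all of them. We try all $(nkD+1)^\ell=M^{O(\ell)}$ sequences of such values. The resulting curves depend on the sequence and not on $f$.

Step 1 increases the degree in $\alpha$ by at most $kNM^{b-1}\le NM^b$. Step 2 takes only $\F$-linear combinations of the $P_\tau$, and does not increase it. So the final curve $\Gamma$ has degree at most $\ell NM^b$ in $\alpha$.

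For some sequence, $\Gamma$ is faithful. Then $f(\Gamma)\in\F[\alpha,y]$ is nonzero and has degree $M^{O(b)}$. Evaluating every candidate curve on a grid gives a hitting-set of size $M^{O(\ell+b)}=(nwd)^{O(\log n/\log\log n)}$.
\end{proof}

\section{Discussion}

Neither theorem reaches polynomial size. For unknown order and $w=n^{\Omega(1)}$, we do not improve the $n^{O(\log n)}$ bound of \cite{AGKS15}. The obstacle is that Lemma~\ref{lem:points} assigns lexicographic weights along the order of the program. A version of that lemma which does not depend on the partition into blocks would be the natural next step.

In known order, the number of blocks merged per round is limited by the degree $M^{O(b)}$ in Lemma~\ref{lem:points}. A set of $M^{O(1)}$ points of degree $M^{O(\log b)}$ with the same property, for all $b\le M$, would give size $(nwd)^{O(\sqrt{\log n})}$ by the same merging argument. We have made no attempt to reduce the exponent $2^{21}$ in Lemma~\ref{lem:words}, so the gain in Theorem~\ref{thm:known} is purely asymptotic.

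Finally, one may ask whether the factor $\log u$ can be removed from Theorem~\ref{thm:unknown}. That would match, in unknown order, the known-order bound of \cite{GKS17}.

\end{document}
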